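\documentclass[12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\a{\mathfrak{a}}
\def\P{{\bf P}}
\def\un{{\bf 1}}
\def\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\begin{frontmatter}

\title{Sharp estimates for the Laplace-type representation of the generalized spherical functions associated to arbitrary root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The generalized spherical functions are Laplace transforms of a positive kernel carried by the convex hull of a Weyl orbit. We determine the size of this kernel, uniformly in both variables, for every root system, in the Dunkl setting and in the trigonometric Dunkl setting. An explicit product bounds the kernel from below for all positive multiplicities. We find exactly the multiplicities for which it also bounds the kernel from above; in rank at least three the condition is $k>1/2$. We also prove, for all root systems and all positive multiplicities, the two-sided estimates of the spherical functions conjectured by Graczyk and Sawyer.
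\end{abstract}

\begin{keyword}
generalized spherical function, Dunkl, root system, Abel transform, intertwining operator, sharp estimates
\end{keyword}

\end{frontmatter}

\section{Introduction}

We first recall the objects involved; see \cite{Opdam,Roesler} for details. Let $R$ be an irreducible reduced root system spanning a Euclidean space $\a$ of dimension $n$, let $W$ be the group generated by the reflections $\sigma_\alpha$, and let $k>0$ be a multiplicity function. We write $\alpha(X)=\ip{\alpha}{X}$. The Dunkl operators and the Cherednik operators are
\begin{align*}
T_\xi=\partial_\xi+\sum_{\alpha\in R_+}k_\alpha\,\alpha(\xi)\,\frac{1-\sigma_\alpha}{\alpha},\qquad
D_\xi=\partial_\xi+\sum_{\alpha\in R_+}k_\alpha\,\alpha(\xi)\,\frac{1-\sigma_\alpha}{1-e^{-\alpha}}-\rho(\xi).
\end{align*}
In the trigonometric setting, $R$ is crystallographic and $\rho=\frac12\sum_{\alpha\in R_+}k_\alpha\alpha$. In the Dunkl setting we put $\rho=0$. In either setting, $G(\lambda,\cdot)$ is the analytic joint eigenfunction with eigenvalues $\ip{\lambda}{\xi}$ and $G(\lambda,0)=1$. Its mean $F(\lambda,\cdot)$ over $W$ is the generalized spherical function. Let $C(X)=\conv(W\cdot X)$. For $X\neq0$,
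\begin{align}
G(\lambda,X)=\int_{C(X)}e^{\ip{\lambda}{H}}\,d\mu_X(H),\qquad
F(\lambda,X)=\int_{C(X)}e^{\ip{\lambda}{H}}\,K(H,X)\,dH,\label{Laplace}
\end{align}
where $\mu_X$ is a positive measure, which represents the intertwining operator. The function $K$ is the kernel of the Abel transform and is $W$-invariant in each variable.

Formula (\ref{Laplace}) for $F$ is classical in the group case \cite{Helgason}. Sawyer proved it in type $A$, with $K>0$ on the interior $C(X)^\circ$ \cite{Sawyer1}, and then treated some families of type $BC$ \cite{Sawyer2}. The positivity of $\mu_X$ is due to R\"osler \cite{Roesler} in the Dunkl setting and to McSwiggen and Sahi \cite{MS} in the trigonometric setting. Recently Jiang, Jing, Liu and Wang \cite{JJLW} (Dunkl setting, see also \cite{Youssfi}) and Langen \cite{Langen2} (trigonometric setting) showed for all root systems that $\mu_X$ is absolutely continuous and has support $C(X)$. Langen had earlier obtained an $L^2$ density in the Dunkl setting for regular $X$ and $k>1/2$ \cite{Langen1}. These results do not say how large $K$ is, which is the question answered here.

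Let $\alpha_1,\dots,\alpha_n$ be the simple roots and $\omega_1,\dots,\omega_n$ the dual basis. For $t\in(0,\infty]^n$ and $\alpha\in R_+$, let $t_\alpha$ be the smallest $t_j$ such that $\alpha_j$ occurs in $\alpha$. For $X$ dominant, that is $X\in\overline{\a^+}$, put
\begin{align}
\Theta(t,X)&=\prod_{\alpha\in R_+}\Big(1+\frac{\alpha(X)}{t_\alpha}\Big)^{-k_\alpha}&&\text{(Dunkl)},\nonumber\\
\Theta(t,X)&=\prod_{\alpha\in R_+}\big(1+\min(\alpha(X),t_\alpha)\big)\Big(1+\frac{\min(\alpha(X),1)}{t_\alpha}\Big)^{-k_\alpha}&&\text{(trigonometric)}.\label{Theta}
\end{align}
A dominant $H$ belongs to $C(X)^\circ$ exactly when $X-H=\sum_j t_j\alpha_j$ with all $t_j>0$. Our main result, Theorem \ref{main}, concerns the estimate
\begin{align}
K(H,X)\asymp e^{-\rho(X)}\,\frac{\Theta(t,X)}{t_1\cdots t_n}.\label{est}
\end{align}
Here and below, the constants $c$, $C$ and those in $\lesssim$, $\asymp$, $O(\cdot)$ depend only on $R$ and $k$. We show that the lower bound in (\ref{est}) always holds, and that the upper bound holds if and only if
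\begin{align}
\begin{cases}
k>0&\text{when $R=A_1$},\\
\sum_{\alpha\in R_+}k_\alpha-2\max k>1&\text{when $R$ is dihedral of type $I_2(q)$, $q\geq4$},\\
\min k>1/2&\text{for every other $R$}.
\end{cases}\label{cond}
\end{align}
For $B_2=I_2(4)$ the condition again reads $\min k>1/2$. In the notation of \cite{Sawyer1}, where $m=2k$, it reads $m>1$ in rank at least two.

In Section \ref{paths}, we write $\mu_X$ as a sum over paths in $W$. Such a description along the ray from $0$ to $X$ is the method of \cite{JJLW}, and a related integral equation is used in \cite{Langen2}. We replace the ray by a broken line on which time and length have the same scale. In Section \ref{spherical}, we use this to estimate $F$ and $G$ for all $k>0$. In Section \ref{kernel}, we prove (\ref{est}) and show that (\ref{cond}) is necessary.

\section{The generalized spherical function as a sum over paths}\label{paths}

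For $J\subset\{1,\dots,n\}$, let $\a_J=\spn\{\alpha_j:j\in J\}$, $R_J=R\cap\a_J$ and $R_J^+=R_+\cap\a_J$, and let $W_J$ be the corresponding group. For a subspace $U$ spanned by roots, $W_U$ is the group generated by the reflections in $R\cap U$. We use the following standard facts (see \cite{Humphreys}).
\begin{itemize}
\item[(W1)] For $Z$ dominant, $Z-wZ$ is a nonnegative combination of simple roots. It lies in $\a_J$ if and only if $wZ\in W_JZ$.
\item[(W2)] If two points of a $W_U$-orbit both maximize $\ip{\omega}{\cdot}$ on that orbit, their difference lies in $\spn\{\alpha\in R\cap U:\alpha(\omega)=0\}$.
\item[(W3)] Let $\xi^+$, $Z^+$ be the $W_J$-dominant conjugates of $\xi$, $Z$. Then $\ip{\xi}{Z}\le\ip{\xi^+}{Z^+}$, with equality if $\alpha(\xi)\alpha(Z)\geq0$ for all $\alpha\in R_J$.
\item[(W4)] If $\alpha\in R_+\cap U$ and $\alpha(Z)>0$, then more roots of $R_+\cap U$ are negative at $\sigma_\alpha Z$ than at $Z$.
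\end{itemize}

\begin{definition}
Let $X=\sum_ix_i\omega_i\ne0$ be dominant, $m_i=\lceil\log_2x_i\rceil\ge-\infty$ and $M=\max_im_i$. Put
\begin{align*}
X(s)=\sum_i x_i\min(1,2^{-m_i}s)\,\omega_i,\qquad s\geq0 .
\end{align*}
For $m\le M$, the \emph{window} $m$ is the interval $[2^{m-1},2^m]$. On it, $X'(s)$ equals $Y_m=\sum_{m_i\geq m}x_i2^{-m_i}\omega_i$, whose nonzero coordinates lie in $(1/2,1]$. A root $\beta\in R_+$ is \emph{active} in window $m$ if $\beta(Y_m)>0$.
\end{definition}

We have $\beta(X(s))\asymp\min(\beta(X),s)$, and a root active in some window is active in all lower windows. In the Dunkl setting our statements are invariant under dilations, so we assume $M\le0$ there. The two products in (\ref{Theta}) are then comparable, and we may use the second one in both settings.

For $s$ in window $m$, $\beta$ active and $w\in W$, define
\begin{align*}
p_\beta(s)&=\frac{k_\beta\,\beta(Y_m)}{\beta(X(s))},& q_\beta(w,s)&=p_\beta(s)&&\text{(Dunkl)},\\
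p_\beta(s)&=\frac{k_\beta\,\beta(Y_m)}{e^{\beta(X(s))}-1},& q_\beta(w,s)&=p_\beta(s)+k_\beta\,\beta(Y_m)\,\un_{w\beta>0}&&\text{(trigonometric)}.
\end{align*}
For inactive $\beta$, both are zero. Consider the Markov chain $w_s$ which starts from $w$ at $s=2^M$, runs towards \emph{decreasing} $s$, and jumps from $v$ to $v\sigma_\beta$ at rate $q_\beta(v,s)$. Let $\P_w$ be its law multiplied by $\exp\int\sum_\beta(q_\beta-p_\beta)\,ds$. Thus a finite piece of path has weight $\exp(-\int\sum_\beta p_\beta\,ds)$ times the product of the rates of its jumps. In particular, $\P_w$ dominates the law of the chain driven by independent Poisson clocks of rates $p_\beta$.

\begin{proposition}
Let $\nu_w$ be the image of $e^{\rho(X)}\mu_{wX}$ under $H\mapsto X-H$. Then $\nu_w$ is the image of $\P_w$ under the \emph{defect}
\begin{align*}
\Delta=\sum_j\Delta_j\alpha_j=\int_0^{2^M}\big(X'(s)-w_sX'(s)\big)\,ds .
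\end{align*}
\end{proposition}

\begin{proof}
Let $g_w(s)=e^{\rho(X(s))}G(\lambda,wX(s))$. Write the eigenvalue equation at the point $wX(s)$ with $\xi=wY_m$, and index its terms by $\alpha=\pm w\beta$. In the trigonometric setting use also $\rho(wY_m)+\rho(Y_m)=\sum_{w\beta>0}k_\beta\beta(Y_m)$. We get
\begin{align*}
g_w'=\Big(\ip{\lambda}{wY_m}-\sum_\beta p_\beta\Big)g_w+\sum_\beta q_\beta(w,s)\,g_{w\sigma_\beta}.
\end{align*}
Apply the Feynman--Kac formula on $[s,2^M]$ and let $s\to0$. Since $g_v(s)\to1$ for all $v$, we obtain $g_w(2^M)=\int e^{\ip{\lambda}{X-\Delta}}d\P_w$.
\end{proof}

The jump $v\to v\sigma_\beta=\sigma_\alpha v$, where $\alpha=v\beta$, is said to have \emph{direction} $\alpha$. The directions available from $v$ in window $m$ are the roots with $\alpha(vY_m)>0$. Such a jump changes $vY_m$ by a multiple of $\alpha$ of size $\asymp1$. It is \emph{ascending} if $\alpha>0$ and \emph{descending} otherwise. An ascending jump increases the length of $v$, and does not decrease any of the numbers $\ip{\omega_j}{\omega_i-v\omega_i}\geq0$. For $m>0$,
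\begin{align}
p_\beta\lesssim e^{-c2^m},\qquad q_\beta\asymp1\ \text{(ascending)},\qquad q_\beta=p_\beta\ \text{(descending)}.\label{large}
\end{align}

\begin{definition}
Fix $t$ with $0<t_j\lesssim2^M$. The \emph{critical} integers are $0$, $M$, the finite $m_i$ and the $\lfloor\log_2t_j\rfloor$. Let $d(m)$ be the distance from $m$ to them, $\eps_m=2^{-d(m)}$, and $J_m=\{j:t_j\geq2^m\}$. Put
\begin{align*}
e_m=-\sum_{\beta\notin R_{J_m},\ \beta(Y_m)>0}k_\beta\quad(m\le0),\qquad
e_m=\#\{\beta\in R_{J_m}:\beta(Y_m)>0\}\quad(m>0).
\end{align*}
Let $\theta_m(v)$ be the smallest $t_j$ such that $\ip{\omega_j}{Y_m-vY_m}\neq0$, or $\infty$ if there is none. The state $v$ is \emph{good} in window $m$ if $\theta_m(v)\geq2^m$, that is, if $vY_m\in Y_m+\a_{J_m}$. \emph{Tilting} a measure on paths means multiplying it by $\exp(-\sum_j\Delta_j/t_j)$.
\end{definition}

We have $\sum_m\eps_m\lesssim1$. Moreover $t_j\geq2^m/\eps_m$ for $j\in J_m$, and $t_j\le2\eps_m2^m$ for $j\notin J_m$. Counting the windows to which each root or index contributes gives
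\begin{align}
\Theta(t,X)\asymp2^{\sum_{m\le M}e_m},\qquad t_1\cdots t_n\asymp2^{\,nM-\sum_{m\le M}(n-|J_m|)}.\label{dyadic}
\end{align}
The tilt is a product over the windows. A time $\tau$ spent at $v$ in window $m$ contributes at most $e^{-c\tau/\theta_m(v)}$ to it.

\begin{lemma}\label{window}
Consider the paths in window $m$ with a given initial state and a given set $S$ of visited states. Let $a_m=\max(1,2^{-m})$.
\begin{enumerate}
\item The times $(\tau_v)_{v\in S}$ spent in these states have density $\lesssim a_m^{|S|-1}$ on the simplex $\sum\tau_v=2^{m-1}$. If $m>0$, the paths containing a descending jump have density $\lesssim e^{-c2^m}$.
\item Let $v_m\in S$ maximize $\theta_m$ and let $\ell_{m,v}=\min(2^m,\theta_m(v))$. The tilt of the window is $\lesssim2^{-m}\ell_{m,v_m}\prod_{v\neq v_m}e^{-c\tau_v/\theta_m(v)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Take a sequence of states with $N$ jumps which visits $v$ exactly $n_v$ times, and let $N'=N+1-|S|$. Lebesgue measure on its holding times gives to $(\tau_v)$ the density $\prod_v\tau_v^{n_v-1}/(n_v-1)!\le2^{mN'}/N'!$. There are at most $|R_+|^N$ sequences and the rates are $\lesssim a_m$. Summing over $N$ settles the case where $m$ is bounded above.

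For large $m$ use (\ref{large}). A sequence without descending jumps has $N'=0$. One with $j\geq1$ descending jumps has $N\le C j$, so all of these together contribute at most $\sum_{j\ge1}(C2^m)^{Cj}e^{-cj2^m}$.

2. We have $\sum_v\tau_v/\theta_m(v)\geq2^{m-2}/\theta_m(v_m)+\frac12\sum_{v\ne v_m}\tau_v/\theta_m(v)$.
\end{proof}

\begin{lemma}\label{small}
Let $m\le0$, let $U$ be a subspace and let $0\le\eta\lesssim1$. Consider the paths in window $m$, with a given initial state, whose jumps have directions in $U$ and whose good states $v$ all satisfy
\begin{align}
\sum\{k_\alpha:\alpha\in R_{J_m}\setminus U,\ \alpha(vY_m)>0\}\geq\eta.\label{eta}
\end{align}
Their tilted mass is at most $2^{e_m-\eta}(1+C\eps_m)$.
\end{lemma}

\begin{proof}
A state which is not good has $\ell_{m,v}\le2\eps_m2^m$. By Lemma \ref{window}, the paths visiting such a state have tilted mass $O(\eps_m)$.

Now let $v$ be good, so that $vY_m=uY_m$ with $u\in W_{J_m}$. The available directions outside $R_{J_m}$ lead to states which are not good. Applying $u^{-1}$ shows that their multiplicities add up to $-e_m$. The directions in (\ref{eta}) are forbidden as well. Since $\beta(X(s))=s\beta(Y_m)+O(\eps_m2^m)$ and $s\le\eps_m$, both $p_\beta$ and $q_\beta$ equal $(k_\beta+O(\eps_m))/s$ for active $\beta$. The paths which stay among good states therefore have mass at most $\exp((e_m-\eta)\log2+O(\eps_m))$.
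\end{proof}

For a path, let $m^*$ be the highest window $m>0$ containing a descending jump, and let $m^*=0$ if there is none. Above window $m^*$ there are at most $|R_+|$ jumps, all ascending. By Lemma \ref{window} a window $m>0$ has mass $\lesssim2^{Cm}$. Hence, for a given value of $m^*$, the windows $1,\dots,m^*$ have total mass $\lesssim e^{-c2^{m^*}}$.

\section{Estimates of the spherical function}\label{spherical}

We begin with the mass of $\mu_X$ near the boundary of $C(X)$.

\begin{theorem}\label{corner}
Let $k>0$, let $X\ne0$ be dominant and let $t\in(0,\infty]^n$. Then
\begin{align*}
\nu_w\{\Delta_j\le t_j\text{ for all }j\}\lesssim\Theta(t,X)\qquad(w\in W),
\end{align*}
and the reverse inequality holds for $w=e$.
\end{theorem}

\begin{proof}
Since $|\Delta|\lesssim2^M$, we may assume $t_j\lesssim2^M$.

\emph{Upper bound.} The tilt is at least $e^{-n}$ on the paths considered. By Lemma \ref{small} with $U=\a$ and $\eta=0$, the windows $m\le0$ contribute $\lesssim2^{\sum_{m\le0}e_m}$.

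Let $s_1>s_2>\cdots$ be the jump times above $2^{m^*}$, and let $\vartheta_1\geq\vartheta_2\geq\cdots$ be the numbers $\min(\beta(X),t_\beta)$, $\beta\in R_+$. We claim that $s_l\lesssim2^{m^*}+\vartheta_l$. Suppose $s_l$ lies in a window $m\geq m^*+2$, and let $v$ be the state after that jump. Every state in window $m-1$ is reached from $v$ by ascending jumps. Hence $\ip{\omega_j}{Y_m-vY_m}\ne0$ forces $t_j\geq\Delta_j\geq c2^m$. So $vY_m\in W_JY_m$ with $J=\{j:t_j\geq c2^m\}$. By (W4), at least $l$ positive roots are negative at $vY_m$. They lie in $R_J$, so $R_J^+$ contains at least $l$ roots active in window $m$. Thus $\vartheta_l\gtrsim2^m$, which proves the claim.

The windows $m>0$ therefore contribute at most
\begin{align*}
C\sum_{m^*\geq0}e^{-c2^{m^*}}\prod_l(2^{m^*}+\vartheta_l)\lesssim\prod_l(1+\vartheta_l)\asymp2^{\sum_{m>0}e_m}.
\end{align*}

\emph{Lower bound.} Start from $e$. In each window $m>0$, make jumps in simple directions $\alpha_j$, $j\in J_m$, until none is available. The number of jumps made so far is the length of the state $v$. By (W4), it is also the number of positive roots negative at $vY_m$. At the end of window $m$ it thus equals $e_m$. By (\ref{large}), these paths have mass $\gtrsim\prod_{m>0}2^{m(e_m-e_{m+1})}=2^{\sum_{m>0}e_m}$, where $e_{M+1}=0$.

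In the windows $m\le0$, use the Poisson clocks and require that only those with $\beta\in R_{J_m}$ ring. This has probability $\asymp2^{\sum_{m\le0}e_m}$. Now $w_s\in W_{J_m}$ in every window $m$, so that $\Delta_j\le Ct_j$. It remains to replace $t$ by $t/C$, using
\begin{align}
\Theta(t,X)\le\Theta(2t,X)\lesssim\Theta(t,X).\label{doubling}
\end{align}
\end{proof}

\begin{corollary}\label{GS}
Let $k>0$ and let $\lambda$ and $X$ be dominant. Then $F(\lambda,X)\asymp G(\lambda,X)$, and both are comparable to
\begin{align*}
e^{\ip{\lambda}{X}}\prod_{\alpha\in R_+}\big(1+\alpha(\lambda)\alpha(X)\big)^{-k_\alpha}
\end{align*}
in the Dunkl setting, and to
\begin{align*}
e^{\ip{\lambda-\rho}{X}}\prod_{\alpha\in R_+}\frac{1+\alpha(X)}{1+\alpha(\lambda)\alpha(X)}\left(\frac{1+\alpha(X)+\alpha(\lambda)\alpha(X)}{1+\alpha(X)}\right)^{1-k_\alpha}
\end{align*}
in the trigonometric setting.
\end{corollary}

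\begin{proof}
Let $t_j=1/\alpha_j(\lambda)$, so that $t_\alpha\asymp1/\alpha(\lambda)$ and the products above are $\asymp\Theta(t,X)$. We have $G(\lambda,wX)=e^{\ip{\lambda-\rho}{X}}\int e^{-\sum\Delta_j/t_j}d\nu_w$. Apply Theorem \ref{corner} to the points $2^lt$, $l\geq0$, and sum using (\ref{doubling}).
\end{proof}

\begin{remark}
Graczyk and Sawyer proved these estimates for $F$ in type $A$ and conjectured them in general \cite{GS1,GS2}. Anker and Trojan estimated $G$ for the dihedral groups in the Dunkl setting \cite{AT}. In the trigonometric setting, the case $\lambda=0$ is due to Schapira \cite{Schapira}, and the case of a fixed $\lambda$ to Narayanan, Pasquale and Pusti \cite{NPP}.
\end{remark}

\section{Estimates of the kernel}\label{kernel}

The threshold $1/2$ comes from the factor $2$ in the following lemma.

\begin{lemma}\label{count}
Let $V\subset\a_J$ be spanned by roots, let $Z\in\a$ and let $P=\{\alpha\in R_J:\alpha(Z)>0\}$. If $P$ positively spans $\a_J/V$, then $|P\setminus V|\geq2\dim(\a_J/V)$.
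\end{lemma}

\begin{proof}
We use induction on $\dim(\a_J/V)$, which we may suppose positive. Let $\pi$ be the orthogonal projection onto $V^\perp$. Choose a relation $\sum_{i=1}^r\kappa_i\pi\beta_i=0$ with $\kappa_i>0$, $\beta_i\in P\setminus V$ and $r\geq2$ minimal. By minimality it is, up to a scalar, the only linear relation among the $\pi\beta_i$. Thus $V'=V+\spn\{\beta_i\}$ has dimension $\dim V+r-1$. The induction hypothesis applies to $V'$, so it is enough to find $2(r-1)$ elements of $P$ in $V'\setminus V$. This is clear if $r=2$.

Let $r\geq3$, and join $i$ to $j$ when $\ip{\pi\beta_i}{\pi\beta_j}<0$. This graph is connected: otherwise the partial sum of the relation over one component would have nonpositive square norm, against minimality. So it has at least $r-1$ edges.

Consider an edge $\{i,j\}$. The mean of the orbit $W_V\beta_j$ is $\pi\beta_j$, so some $\beta'\in W_V\beta_j$ has $\ip{\beta_i}{\beta'}<0$. We have $\beta'(Z)\geq0$, since otherwise $\beta_j$ and $-\beta'$ would give a relation with $r=2$. Hence $\sigma_{\beta'}\beta_i=\beta_i+\kappa\beta'$, with $\kappa>0$, lies in $P\cap V'$. Its projection is $\pi\beta_i+\kappa\,\pi\beta_j$. By the uniqueness of the relation, these projections are nonzero, differ for different edges, and differ from all the $\pi\beta_l$. We have found $2r-1$ elements.
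\end{proof}

For a path, let $U_m$ be the span of the directions of its jumps in the windows $\geq m$, with $U_{M+1}=0$. Put
\begin{align*}
V_m=\spn(R_{J_m}\cap U_m),\qquad c_m=|J_m|-\dim V_m .
\end{align*}
The next lemma says that a path which ends at an interior point and has $c_m>0$ must avoid many jumps.

\begin{lemma}\label{interior}
There is $\eps^*>0$ with the following property. Let $H$ be dominant, $X-H=\sum t_j\alpha_j$ with $t_j>0$, and $\eps_m\le\eps^*$. Consider a path with $|X-H-\Delta|\le2^m$ and $\Delta_j\le2t_j$ for all $j$, and a good state $v$ which it visits in window $m$. Then
\begin{align}
\#\{\alpha\in R_{J_m}\setminus U_m:\alpha(vY_m)>0\}\geq2c_m.\label{two}
\end{align}
If (\ref{cond}) holds, the multiplicities of these roots add up to at least $(1+\delta)c_m$, where $\delta\in(0,1]$ depends only on $R$ and $k$.
\end{lemma}

\begin{proof}
Write $J=J_m$ and $\omega=\sum_{j\notin J}\omega_j$. We have
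\begin{align*}
X-\Delta=\sum_ix_i2^{-m_i}\int_0^{2^{m_i}}w_s\omega_i\,ds.
\end{align*}
Let $m_i\geq m$ and $s\geq2^m$. Then $w_s\in W_{U_m}v$, and $v\omega_i\in\omega_i+\a_J$ because $v$ is good. If also $w_s\omega_i\in\omega_i+\a_J$, then both vectors maximize $\ip{\omega}{\cdot}$ on $W\omega_i$, and (W2) gives $w_s\omega_i\in v\omega_i+V_m$. Otherwise $\ip{\omega}{\omega_i-w_s\omega_i}\gtrsim1$, and the set of such $s$ has measure $\lesssim\ip{\omega}{\Delta}\lesssim2^m$. Consequently, with $\tilde X=\sum_{m_i\geq m}x_i\omega_i=X+O(2^m)$,
\begin{align}
H\in v\tilde X+V_m+O(2^m).\label{near}
\end{align}
The vectors $\tilde X$ and $Y_m$ have the same sign on every root, and $v\tilde X\in W_J\tilde X$.

We claim that $P=\{\alpha\in R_J:\alpha(vY_m)>0\}$ positively spans $\a_J/V_m$. If not, some unit vector $\xi\in\a_J\cap V_m^\perp$ is nonnegative on $P$. By (W3), $\ip{\xi}{v\tilde X}=\ip{\xi^+}{\tilde X}$ and $\ip{\xi}{H}\le\ip{\xi^+}{H}$. Then (\ref{near}) gives
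\begin{align*}
C2^m\geq\ip{\xi^+}{X-H}=\sum_jt_j\,\alpha_j(\xi^+)\geq(c/\eps_m-C)\,2^m,
\end{align*}
which is false when $\eps^*$ is small. Lemma \ref{count} now gives (\ref{two}).

The last assertion follows at once if $\min k>1/2$. If $|J|\le1$, then $|P|\le1$ and so $c_m=0$. In the remaining case $R_J=R$ is dihedral. Then $V_m\neq0$, because $P$ lies in an open half-plane. If $V_m$ is a line, $P\setminus V_m$ contains one of $\pm\alpha$ for all but at most two positive roots $\alpha$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{main}
Let $k>0$, in the Dunkl or in the trigonometric setting. Let $X\neq0$ be dominant, and for dominant $H\in C(X)^\circ$ write $X-H=\sum_jt_j\alpha_j$.
\begin{enumerate}
\item For almost every $H$, $K(H,X)\gtrsim e^{-\rho(X)}\,\Theta(t,X)/(t_1\cdots t_n)$.
\item If (\ref{cond}) holds, then $K(\cdot,X)$ is continuous on $C(X)^\circ$ and the two-sided estimate (\ref{est}) holds for every $H$.
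\item If (\ref{cond}) fails, there is no constant for which the upper bound in (\ref{est}) holds for every $X$ and almost every $H$.
\end{enumerate}
Parts 1 and 2 also hold for the density of $\mu_X$ on the dominant part of $C(X)^\circ$.
\end{theorem}

Put $y=X-H$, and note that $t_j\lesssim2^M$. The function $K(\cdot,X)$ is the mean of the densities of the $\mu_{wX}$. It is therefore enough to compare the density of $\nu_w$ at $y$ with $\Theta(t,X)/(t_1\cdots t_n)$, from below for $w=e$ and from above for all $w$.

We use the following consequence of Brunn's concavity theorem. Let $\Pi\subset{\bf R}^d$ be an affine image of a convex body of dimension $N$. Suppose $\Pi$ has diameter at most $\Lambda T$ and contains the ball $B(z,2\eta T)$. Then
\begin{itemize}
\item[(B)] the image of the uniform probability has density at least $c(N,\eta,\Lambda)\,T^{-d}$ on $B(z,\eta T)$.
\end{itemize}
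Indeed, the density is at least $1/\mathrm{vol}\,\Pi$ somewhere, and a positive power of it is concave on $\Pi$.

\begin{proof}[Proof of part 1]
Let $\Gamma$ be a rapidly increasing function. By the pigeonhole principle applied to consecutive ratios, the numbers $1,t_1,\dots,t_n$ can be split into groups so that ratios within a group are at most $A$, while different groups are separated by a factor at least $\Gamma(A)$. Here $A$ is bounded in terms of $\Gamma$ and $n$. We take a power of two $\Lambda$ large in terms of $A$, and $\Gamma(A)$ large in terms of $\Lambda$ and $A$. In this proof $\gtrsim$ and $\asymp$ may depend on $A$ and $\Lambda$, which are bounded in the end, but $c$ and $C$ may not.

Let $J^0$ be the set of $j$ such that the group of $t_j$ lies above that of $1$. It is empty in the Dunkl setting. Let $L_1,\dots,L_r$ be the groups of the other indices in decreasing order, and let $J^l=J^0\cup L_1\cup\dots\cup L_l$. Choose powers of two $T_l$ with $T_l\le t_j\le2AT_l$ for $j\in L_l$, and let $s_0$ be the least power of two which is at least $A\Lambda$.

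\emph{Step 1: the times $s\le s_0$.} Run the Poisson clocks from the state $e$ at time $s_0$, and let $\Delta^0$ be the defect. We show that $(\Delta^0_j)_{j\notin J^0}$ has, near $(t_j)_{j\notin J^0}$, a density
\begin{align}
\gtrsim\prod_{j\notin J^0}t_j^{-1}\prod_{\beta\in R_+\setminus R_{J^0}}\Big(1+\frac{\min(\beta(X),1)}{t_\beta}\Big)^{-k_\beta}.\label{step1}
\end{align}
Condition on the event that, for each $l\ge1$, the clocks $\beta\in R_{J^l}\setminus R_{J^{l-1}}$ do not ring in $(\Lambda T_l,s_0]$. Integrating $p_\beta$ shows that its probability is comparable to the second product in (\ref{step1}).

The blocks $B_l=[T_l/\Lambda,\Lambda T_l]$ are disjoint. For each window $m$ in $B_l$, prescribe a word of bounded length in active reflections of $W_{J^l}$ whose product is $e$ and whose partial products, applied to $Y_m$, give all of $W_{J^l}Y_m$. It is obtained by exploring this orbit and retracing the steps. Keep only the paths which follow these words. Their holding times have a law which is $\gtrsim$ the uniform probability on a product of simplices. The states outside the blocks do not depend on these times, and we fix the path there.

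Let $\pi_l$ denote the coordinates with index in $L_l$. At times $s>\Lambda T_l$ the state lies in $W_{J^{l-1}}$, and $\pi_l$ is invariant under this group. Hence $\pi_l\Delta^0=y_l+z_l$, where $y_l$ depends only on the holding times in $B_l$, while $z_l$ depends only on those in lower blocks and $|z_l|\le CT_l/\Lambda$. The system is triangular, so (\ref{step1}) follows if $y_l$ has density $\gtrsim T_l^{-|L_l|}$ on $B(\pi_ly,cT_l)$.

The range of $y_l$ is $\Pi=\pi_l(\hat X-\conv(W_{J^l}\hat X))$, where
\begin{align*}
\hat X=\sum\hat x_i\omega_i=X(\Lambda T_l)-X(T_l/\Lambda),\qquad\hat x_i\geq\min(x_i,\Lambda T_l/2)-T_l/\Lambda .
\end{align*}
By (B), we only have to show that $\Pi\supset B(\pi_ly,cT_l)$. For $\xi\in\spn\{\omega_j:j\in L_l\}$, let $\varphi_i(\xi)=\max_{u\in W_{J^l}}\ip{\xi}{u\omega_i-\omega_i}\geq0$. A point $z$ lies in $\Pi$ exactly when $\sum_i\hat x_i\varphi_i(\xi)+\ip{\xi}{z}\geq0$ for all such $\xi$. The $\varphi_i$ are linear on each cone cut out by the Weyl chambers. It is thus enough to prove
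\begin{align}
\sum_i\hat x_i\varphi_i(\xi)+\ip{\xi}{y}\geq cT_l\label{deep}
\end{align}
for the finitely many unit vectors $\xi$ on the edges of these cones. Let $\xi^+$ be the $W_{J^l}$-dominant conjugate of $\xi$. By (W3),
\begin{align*}
\sum_ix_i\varphi_i(\xi)+\ip{\xi}{y}=\ip{\xi^+}{X}-\ip{\xi}{H}\geq\sum_jt_j\,\alpha_j(\xi^+)\geq cT_l-\frac{CAT_l}{\Gamma(A)}.
\end{align*}
If $\varphi_i(\xi)>0$ for some $i$ with $x_i>\Lambda T_l/2$, the left side of (\ref{deep}) is at least $(c\Lambda-CA)T_l$. Otherwise, replacing $x_i$ by $\hat x_i$ loses at most $CT_l/\Lambda$. This proves (\ref{deep}) and (\ref{step1}).

If $J^0=\emptyset$, we allow no jump above $s_0$, which has weight $\gtrsim1$ by (\ref{large}), and part 1 follows. In particular, it is now proved in the Dunkl setting.

\emph{Step 2: the times $s\geq s_0$.} Let $J=J^0\ne\emptyset$ and $X^\circ=X-X(s_0)$. For $v\in W_J$, let $\partial_v$ be the divided difference operator in the variable $\lambda$, and let $h_v(Z)=\partial_ve^{\ip{\lambda}{Z}}$. The Leibniz rule for these operators \cite{BGG} says that the derivative of $h_v$ in a direction $Y$ is
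\begin{align*}
\ip{\lambda}{vY}\,h_v+\sum_{\beta\in R_J^+,\ \ell(v\sigma_\beta)=\ell(v)-1}\ip{Y}{\beta^\vee}\,h_{v\sigma_\beta}.
\end{align*}
Also $h_v(0)=\delta_{v,e}$. Integrate along $Z=X-X(s)$, from $s=2^M$ to $s=s_0$. We find that $h_v(X^\circ)$ is the integral of $\exp\int\ip{\lambda}{w_sX'(s)}\,ds$ over the paths from $e$ to $v$ in $W_J$ whose jumps raise the length by one, a jump having weight $\ip{X'(s)}{\beta^\vee}$ (compare \cite{PS}). By (\ref{large}), $\P_e$ dominates a constant multiple of this measure on paths.

Let $F_1$ be the spherical function of $R_J$ in the Dunkl setting with $k=1$. For the longest element $w_0$ of $W_J$, Harish-Chandra's formula \cite{Helgason} gives $h_{w_0}(Z)=c\,F_1(\lambda,Z)\prod_{\beta\in R_J^+}\beta(Z)$. Write $w_0=vw_1$, where $w_1$ is the longest element of $W_J$ fixing $X^\circ$, so that $\partial_{w_0}=\partial_v\partial_{w_1}$. For $Z=X^\circ+\epsilon\sum\omega_i$ we have $\partial_{w_1}e^{\ip{\lambda}{Z}}=\epsilon^{\ell(w_1)}(c+O(\epsilon))e^{\ip{\lambda}{X^\circ}}$ for fixed $\lambda$, with $c>0$. Letting $\epsilon\to0$,
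\begin{align*}
h_v(X^\circ)=c\,F_1(\lambda,X^\circ)\prod_{\beta\in R_J,\ \beta(X^\circ)>0}\beta(X^\circ).
\end{align*}

Let $z\in\a_J$ have coordinates within $Cs_0$ of the $t_j$, $j\in J$. Then $X^\circ-z$ is within $Cs_0$ of $H$. Since $H$ is dominant, the same is true of the $W_J$-dominant conjugate of $X^\circ-z$. Moreover $t_j\geq\Gamma(A)$ is much larger than $s_0$. Apply part 1 in the Dunkl setting with $k=1$ to the irreducible components of $R_J$. It shows that, for the paths from $e$ to $v$, the defect accumulated above $s_0$ has at almost every such $z$ a density
\begin{align}
\gtrsim\prod_{j\in J}t_j^{-1}\prod_{\beta\in R_J,\ \beta(X^\circ)>0}\frac{\beta(X^\circ)}{1+\beta(X^\circ)/t_\beta}
\gtrsim\prod_{j\in J}t_j^{-1}\prod_{\beta\in R_J^+}\big(1+\min(\beta(X),t_\beta)\big).\label{step2}
\end{align}
Here we used that $\beta(X^\circ)=\beta(X)+O(s_0)$, and that $\beta(X^\circ)$ is either $0$ or at least $cs_0$.

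Starting Step 1 from $v\in W_J$ instead of $e$ does not change the coordinates $\Delta^0_j$, $j\notin J$, and $|\Delta^0|\le Cs_0$. Hence the density of $\nu_e$ near $y$ is $\gtrsim$ the product of (\ref{step1}) and (\ref{step2}). The factors of $\Theta(t,X)$ missing from this product are $\asymp1$.
\end{proof}

\begin{proof}[Proof of part 2]
\emph{Step 1: the type of a path.} Call a window $m$ \emph{marked} if $U_m\neq U_{m+1}$, or if $m>m^*$ and it contains a jump. There are at most $n+|R_+|$ marked windows. The \emph{type} $\mathcal T$ of a path consists of $m^*$, the set $E$ of marked windows, and the sets $S_m$ of states visited in the windows $m\in E$. It does not depend on $H$, and it determines all the $U_m$.

Since $R$ is irreducible, the directions available from any state span $\a$. So for almost every path, $U_m=\a$ when $m$ is low enough, and we consider only such types. Let $\nu^{\mathcal T}$ be the part of $\nu_w$ of type $\mathcal T$.

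Fix the states at the ends of the marked windows, for which there are boundedly many choices. The tilted law of $\Delta$ is then dominated by a convolution. We bound the marked windows in supremum norm and the others in total mass.

\emph{Step 2: the marked windows.} Use the notation of Lemma \ref{window}. Up to a constant vector, the defect of the marked windows is $\sum\tau_{m,v}z_{m,v}$, where $m\in E$, $v\in S_m\setminus\{v_m\}$ and $z_{m,v}=v_mY_m-vY_m$. Let $Q=\sum\ell_{m,v}^2\,z_{m,v}\otimes z_{m,v}$. By the Cauchy--Binet formula, some $n$ of the vectors $\ell_{m,v}z_{m,v}$ have determinant $\gtrsim(\det Q)^{1/2}$. Solve for the corresponding $n$ times and integrate over the others. By Lemma \ref{window}, the tilted density is
\begin{align}
\lesssim(\det Q)^{-1/2}\prod_{m\in E}\Big[(a_m2^m)^{|S_m|-1}\prod_{v\in S_m}2^{-m}\ell_{m,v}\Big]\asymp(\det Q)^{-1/2}\,2^{\sum_{p\le M}(N_p-b_p)}.\label{marked}
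\end{align}
Here $N_p=\sum_{m\in E,\,m\geq p}(|S_m|-1)$ for $p>0$ and $N_p=0$ for $p\le0$, while
\begin{align*}
b_p=\#\{(m,v):m\in E,\ m\geq p,\ v\in S_m,\ \theta_m(v)<2^p\}.
\end{align*}

The directions of the jumps in the marked windows $m\geq p$ are roots which span $U_p$. Each of them is, up to a factor $\asymp1$, a difference of two vectors $vY_m$ with $v\in S_m$. Hence $\sum_{m\geq p}z_{m,v}\otimes z_{m,v}\gtrsim1$ on $U_p$. Let $b_p'\le b_p$ be the number of these $z_{m,v}$ with $\theta_m(v)<2^p$. On the subspace of $U_p$ orthogonal to them we have $Q\gtrsim4^p$. Let $f_p\geq\dim U_p-b'_p$ be the dimension of this subspace. By the min-max principle, the $j$-th largest eigenvalue of $Q$ is $\gtrsim4^{M-\#\{p\le M:f_p<j\}}$. With (\ref{dyadic}), this gives
\begin{align*}
(\det Q)^{-1/2}\lesssim(t_1\cdots t_n)^{-1}\,2^{\sum_p(|J_p|-f_p)}.
\end{align*}

Suppose $b_p>0$, so that some $S_m$ with $m\geq p$ contains a state with $\theta_m(v)<2^p$. If $\theta_m(v_m)<2^p$, then $b_p'<b_p$. Otherwise $z_{m,v}\notin\a_{J_p}$, and so $\dim V_p<\dim U_p$. In all cases $f_p\geq\dim V_p-b_p+\un_{b_p>0}$. The bound (\ref{marked}) is therefore
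\begin{align}
\lesssim(t_1\cdots t_n)^{-1}\,2^{\sum_p(N_p+c_p-\un_{b_p>0})}.\label{marked2}
\end{align}

The same computation without the tilt shows that the windows $m\geq\min(E\cup\{1\})$ give a bounded density. The lower windows are not constrained by the type, and they give an absolutely continuous measure, by (\ref{Laplace}) at a point $X(s)$. So $\nu^{\mathcal T}$ has a continuous density $K^{\mathcal T}$.

\emph{Step 3: the other windows.} Suppose $K^{\mathcal T}(y)>0$. We compute it from the paths whose defect lies in an arbitrarily small ball around $y$. Their tilt is $\asymp1$, and Lemma \ref{interior} applies to them in every window $p\geq\min(E\cup\{1\})$ with $\eps_p\le\eps^*$. In the lower windows, $c_p=0$.

Call $p$ \emph{regular} if $p\notin E$, $\eps_p\le\eps^*$ and $p\notin\{1,\dots,m^*\}$. The windows $1,\dots,m^*$ change our bounds by a factor $\lesssim e^{-c2^{m^*}}$, by Lemma \ref{window}. The other irregular $p$ are bounded in number, and each changes them by a bounded factor.

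Let $p\le0$ be regular. By Lemma \ref{interior} we may use Lemma \ref{small} with $U=U_p$ and $\eta=(1+\delta)c_p$. Together with its term in (\ref{marked2}), window $p$ contributes at most $2^{e_p-u_p}(1+C\eps_p)$, where
\begin{align*}
u_p=\delta c_p+\un_{b_p>0}.
\end{align*}

Let $p>m^*$ be regular. Window $p$ has mass at most $1$ and is spent in a single state $v$. This state is good, provided $\eps^*$ is small, since otherwise $\Delta_j\gtrsim2^p$ for some $j\notin J_p$. It is reached by $N_p$ ascending jumps. Therefore all states $v'$ visited in windows $m\geq p$ satisfy $v'Y_m\in Y_m+\a_{J_p}$, and $U_p=V_p$. By (W4) and (\ref{two}),
\begin{align*}
N_p\le\#\{\alpha\in R\cap V_p:\alpha(vY_p)>0\}\le e_p-2c_p .
\end{align*}
So the contribution of $p$ is at most $2^{e_p-u_p}$, where now
\begin{align*}
u_p=e_p-N_p-c_p\geq c_p.
\end{align*}

Multiplying these bounds and using (\ref{dyadic}), we get
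\begin{align}
K^{\mathcal T}(y)\lesssim\frac{\Theta(t,X)}{t_1\cdots t_n}\ e^{-c2^{m^*}}\,2^{-\sum_{p\ \mathrm{regular}}u_p}.\label{type}
\end{align}

\emph{Step 4: the sum over types.} We claim that $\sum u_p\geq\delta(d(m)-m^*)-C$ for every $m\in E$. We may assume that $d(m)-m^*$ is large. On the range $|p-m|<d(m)-m^*$, the set $J_p=J$ and the number $e_p$ are constant, and all but boundedly many $p$ are regular. There are three cases.
\begin{itemize}
\item If $m<0$ and $U_{m+1}\not\supset\a_J$, then $c_p\geq1$ for the $p>m$ in the range.
\item If $m<0$ and $U_{m+1}\supset\a_J$, then window $m$ contains a jump with direction outside $\a_J$. So some $v\in S_m$ has $vY_m\notin Y_m+\a_J$, and $b_p\geq1$ for the $p<m$ in the range.
\item If $m>0$, choose a regular $p_0<m$ in the range. Window $m$ contains a jump, so $N_p<N_{p_0}\le e_{p_0}=e_p$ for the $p>m$ in the range. For these $p$, when regular, $u_p\geq1$ whether or not $c_p=0$.
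\end{itemize}
This proves the claim. Since $|E|$ is bounded, (\ref{type}) gives
\begin{align*}
K^{\mathcal T}(y)\lesssim\frac{\Theta(t,X)}{t_1\cdots t_n}\ e^{-c2^{m^*}}\prod_{m\in E}2^{-c\,d(m)}.
\end{align*}
There are boundedly many critical integers, and boundedly many types for given $m^*$ and $E$. The sum over all types is thus $\lesssim\Theta(t,X)/(t_1\cdots t_n)$. It converges uniformly when $H$ ranges over a compact subset of $\overline{\a^+}\cap C(X)^\circ$. This proves the upper bound and the continuity. By continuity, the bound of part 1 now holds at every $H$.
\end{proof}

\begin{proof}[Proof of part 3]
Replace $(H,X)$ by $(\epsilon H,\epsilon X)$ and let $\epsilon\to0$. The rescaled trigonometric measures converge weakly to the Dunkl ones \cite[Theorem 4.13]{DeJeu}, so the trigonometric upper bound implies the Dunkl one. Suppose then that the latter holds while (\ref{cond}) fails.

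There is an irreducible subsystem $R_J$ of rank two for which (\ref{cond}) fails. Indeed, when $n\geq3$ every root is conjugate to a root of some $R_J$ of type $A_2$ or $B_2$. Take all $x_i=1$, except that, if $R_J\ne A_2$, we take $x_j=0$ for one $j\in J$ with $k_{\alpha_j}=\max_{R_J}k$. Then $X(s)=sX$ on $[0,1]$, and the active clocks have rates $k_\beta/s$. Let $\mu^J$ be the law of $H^J=\int_0^1w_sX\,ds$ when only the clocks of $R_J$ are used. It is carried by the polygon $\conv(W_JX)$.

\emph{The density of $\mu^J$ is locally bounded inside the polygon.} This is clear if $n=2$. Otherwise let $\gamma=\sum_{\beta\in R_+\setminus R_J}k_\beta$. With probability $\epsilon^\gamma$, independently of $H^J$, no clock outside $R_J$ rings in $[\epsilon,1]$, and then $X-\Delta=H^J+O(\epsilon)$. Let $B$ be a disc of radius $r$ in a fixed compact part of the open polygon. The points within $O(\epsilon)$ of $B$ have $W_J$-conjugates which are dominant, with $t_j\asymp1$ for $j\in J$ and $t_j\lesssim\epsilon$ for $j\notin J$. There the upper bound is $\lesssim\prod_{j\notin J}t_j^{-1}\prod_{\beta\in R_+\setminus R_J}t_\beta^{k_\beta}$. Integrating it gives $\epsilon^\gamma\mu^J(B)\lesssim(r+\epsilon)^2\epsilon^\gamma$, so $\mu^J(B)\lesssim r^2$.

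\emph{The density of $\mu^J$ is unbounded along a diagonal.} If $R_J=A_2$, let $\zeta$ be its highest root. Otherwise let $\sigma_\zeta$ exchange $X$ with a vertex two steps away. This reflection fixes the vertex between them, so $k_\zeta=\max_{R_J}k$. In both cases the open segment from $X$ to $\sigma_\zeta X$ lies inside the polygon. At either end, the jumps with direction other than $\pm\zeta$ have total rate $\kappa/s$, where $\kappa\le1$ because (\ref{cond}) fails. Let $\xi\in\a_J$ be a unit vector orthogonal to $\zeta$. Then $\ip{\xi}{uX-X}$ takes both signs for $u\in W_J$.

Fix a large power of two $\Lambda$. For $m$ sufficiently negative, consider the following event. Above $2^m$ all jumps have direction $\pm\zeta$, and the path spends a time at least $1/8$ at each end of the segment. In each window of $[2^m/\Lambda,2^m]$ it follows a prescribed closed word visiting all the vertices, as in part 1. These events are disjoint and have probability $\asymp2^{\kappa m}$. On them, $H^J$ stays in a fixed compact part of the open polygon.

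The prescribed windows let $\ip{\xi}{H^J-X}$ range over an interval containing $[-c2^m,c2^m]$, and the lower ones add $O(2^m/\Lambda)$. By (B), the $m$-th event gives this variable a density $\gtrsim2^{(\kappa-1)m}$ on $[-c2^{m-1},c2^{m-1}]$. The sum over $m\to-\infty$ diverges. So the part of the compact set where $|\ip{\xi}{H^J-X}|\le r$ has a mass which is not $O(r)$, a contradiction.
\end{proof}

\begin{remark}
Reducible root systems are handled by taking products. For $BC_n$ in the trigonometric setting, let $R$ consist of the indivisible roots and add to $p_\beta$ and $q_\beta$ the terms coming from $2\beta$. The estimates of the rates which we used remain true with $k_\beta+k_{2\beta}$ in place of $k_\beta$. All the results therefore hold with this substitution in (\ref{Theta}), (\ref{cond}) and the products of Corollary \ref{GS}, and with the usual $\rho$.
\end{remark}

\begin{remark}
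Continuity cannot be replaced by the smoothness stated in \cite{Sawyer1}. For $A_2$ with $k=1$ in the Dunkl setting, $K(H,X)$ is a multiple of $\min(t_1,t_2,x_1,x_2)$ for dominant $H$ and regular $X$.
\end{remark}

\section{Conclusion}

The proofs rely only on the first order system satisfied by $G$, and not on an iterative formula, which is why they cover every root system. Condition (\ref{cond}) holds for all irreducible symmetric spaces whose indivisible roots satisfy $m_\alpha+m_{2\alpha}\geq2$, and it just fails for ${\bf SL}(n,{\bf R})/{\bf SO}(n)$, $n\geq3$.

When (\ref{cond}) fails, the lower bound of Theorem \ref{main} and the two-sided bounds of Section \ref{spherical} remain valid. We have not obtained a pointwise upper bound in that range. Part 3 of Theorem \ref{main} shows that it would need further factors, which account for the polytopes $\conv(W_UwX)$ crossing the interior of $C(X)$.

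\end{document}
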